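\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbf H}
\newcommand{\ee}{\mathbf e}
\newcommand{\dd}{\mathbf d}
\newcommand{\OO}{\mathcal O}
\newcommand{\oo}{\mathfrak o}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Kk}{\mathcal K}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Ww}{\mathcal W}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sym}{\mathrm{sym}}

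\begin{document}

\title{Quantum Variance on Arithmetic Hyperbolic Three Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the quantum variance of Hecke eigenfunctions on the compact quotients of hyperbolic three space attached to maximal quaternion orders over imaginary quadratic fields of class number one. For forms of any fixed weight, the harmonically weighted variance of the microlocal lifts is asymptotic to the classical variance of the geodesic flow times a central $L$ value. This extends theorems of Luo, Sarnak, Zhao and Nelson on surfaces. The main step is to show that a theta function and a cusp form on $SL(2,\C)$ which oscillate on the same scale become independent. We do this using the wave equation and the dynamics of $Sp(4,\Z)\backslash Sp(4,\R)$.
\end{abstract}

\section{Introduction}

Let $Y$ be a compact negatively curved manifold, and let $\mu_j$ be the microlocal lifts of its Laplace eigenfunctions, with frequencies $r_j$. If $\phi$ is a function of mean zero on $S^*Y$, then $\mu_j(\phi)$ is small for most $j$, and a basic problem of quantum chaos is to find out how small. Feingold and Peres \cite{FP} and Eckhardt et al.\ \cite{E} predict that on a generic $Y$, of any dimension, the quantum variance
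\[
\sum_{r_j\le T}|\mu_j(\phi)|^2
\]
is asymptotic to a constant times $T$ times the variance of $\phi$ along the geodesic flow. The general upper bound, due to Zelditch \cite{Ze2}, is $O(T^{\dim Y}/\log T)$.

The problem has been solved for Hecke eigenfunctions on arithmetic surfaces. Luo and Sarnak \cite{LS} treated holomorphic forms on the modular surface, Zhao \cite{Zh} and Sarnak and Zhao \cite{SZ} treated Maass forms, and Nelson \cite{N2,N3} treated compact quotients, first $p$-adic and then real. If $\phi$ generates an automorphic representation $\sigma$, the answer has the form
\begin{equation}\label{shape}
\sum_{r_\pi\le T}L(1,\Ad\pi)|\mu_\pi(\phi)|^2\sim c\,T\,L(1/2,\sigma)\times(\text{classical variance of }\phi).
\end{equation}
We shall prove (\ref{shape}) for compact arithmetic quotients of $\mathbb H^3$.

In dimension three, $\mu_\pi(\phi)\to0$ for Hecke--Maass forms by a theorem of Shem-Tov and Silberman \cite{SS}. Ichino's formula \cite{I}, which was made quantitative at complex places by Marshall \cite{Ma}, relates (\ref{shape}) to the first moment of $L(1/2,\Ad\pi\times\sigma)$. On a surface this family has $T^2$ members of conductor $T^4$, but on a three manifold it has $T^3$ members of conductor $T^8$. When $\sigma$ is an Eisenstein series on a Bianchi manifold one obtains the second moment of symmetric square $L$ functions, and the upper bound $O(T^{3+\epsilon})$ for this was proved only recently, by Li and Qi \cite{LQ}. We know of no asymptotic formula for the quantum variance of a hyperbolic three manifold in the literature.

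We begin with Nelson's method \cite{N2,N3}. It expresses the variance through integrals $\int|\theta h|^2$, where $\theta$ is an elementary theta function and $h$ is a theta lift of $\phi$, and it produces the main term from $\|\theta\|^2\|h\|^2$. On a surface, one factor is a distant translate relative to the other, and they decorrelate by mixing. The forms of fixed weight occupy only a line in the two dimensional unitary dual of $SL(2,\C)$. As a result our $\theta$ and $h$ oscillate on the same scale, and the trivial bound for the off-diagonal terms is as large as the main term.

We get around this by embedding $SL(2,\C)$ in $Sp(4,\R)$. Transversally to $SL(2,\R)$, the function $\theta$ is a theta sum of genus two and $h$ is an approximate solution of the wave equation in $2+1$ dimensions. To each point and each scale there corresponds a symplectic lattice in $\R^4$. We show that if this lattice has exactly one short direction, then the intensity of a wave can correlate with $|\theta|^2$ only if the wave itself correlates with a theta sum, which $h$ does not. These lattices equidistribute as the scale shrinks, and it follows that the limiting density of the correlation vanishes.

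The paper is organised as follows. Section \ref{notation} fixes notation and section \ref{results} states the results. Section \ref{lifts} introduces $\theta$ and $h$ and formulates their independence, which is proved in sections \ref{counting} to \ref{independence}. We compute the variance in section \ref{variance}, and restate the answer as a moment of $L$ functions in section \ref{moment}.

\section{Notation}\label{notation}

Let $F$ be an imaginary quadratic field of class number one, with integers $\oo$. Let $\OO$ be a maximal order in a quaternion division algebra $B$ over $F$, and identify $B\otimes_F\C$ with $M_2(\C)$. Put $G=SL(2,\C)$ and $K=SU(2)$, let $M$ be the diagonal subgroup of $K$, and set
\[
m(z)=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},\quad g_\tau=m(e^{\tau/2}),\quad w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\quad \ee=m(-i).
\]
The group $\Gamma$ of elements of norm one in $\OO$ is a cocompact lattice in $G$. We give $X=\Gamma\backslash G$ its invariant probability measure. Then $Y=X/K$ is a hyperbolic three manifold or orbifold, $S^*Y=X/M$, the geodesic flow is $g_\tau$, and $w$ reverses time.

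For $n\in\oo$ nonzero, let $\OO(n)$ be the set of elements of norm $n$, and define
\[
T_nu(x)=|n|^{-1}\sum_{\gamma\in\Gamma\backslash\OO(n)}u(n^{-1/2}\gamma x).
\]
By strong approximation and multiplicity one, the functions of mean zero in $L^2(X)$ form an orthogonal sum of joint eigenspaces $\pi$ of the $T_n$, each irreducible under $G$. We write $\lambda_\pi(n)$ for the eigenvalues. Each $\pi$ determines an automorphic representation of $B^\times$ up to twist, so $L(s,\Ad\pi)$ is defined. All $L$ functions are taken without gamma factors.

The normaliser of $\OO$ in $B^\times$ acts on each eigenspace by signs, and we call an eigenspace $\sigma$ \emph{even} if this action is trivial. In that case $\sigma$ gives an automorphic representation of $PB^\times$ which is trivial at the primes where $B$ ramifies, and $L(s,\sigma)$ is defined.

For $k\in2\Z$, let $I_{k,r}$ be unitarily induced from $m(z)\mapsto(z/|z|)^k|z|^{2ir}$. It acts on
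\[
W_k=\{v\in L^2(K):v(m(e^{i\beta})\kappa)=e^{ik\beta}v(\kappa)\}.
\]
Let $\Ff_k$ be the set of $\pi$ isomorphic to $I_{k,r_\pi}$ for some $r_\pi>0$, and let $\iota_\pi:W_k\to\pi$ be a unitary isomorphism. Up to finitely many exceptions, $\Ff_0$ corresponds to the Hecke--Maass forms $u_\pi=\iota_\pi(1)$ on $Y$, of eigenvalue $1+r_\pi^2$, and $\Ff_{\pm2}$ to the coexact one forms.

We write $e(x)=e^{2\pi ix}$. The letter $c$ denotes a positive constant depending only on $\OO$, whose value may change from one occurrence to the next.

\section{Statement of Results}\label{results}

We use the representation theoretic microlocal lift of Zelditch \cite{Ze1} and Silberman and Venkatesh \cite{SV}, which was extended to nonzero weight by Marshall \cite{Ma}. Fix a $K$-finite $v\in W_k$ with $v(1)=1$, taking $v=1$ if $k=0$. Let $\delta_N\in W_k$ be the vector that represents evaluation at $1$ on the $K$-types of dimension at most $N$. For $\pi\in\Ff_k$ and a $K$-finite $\phi\in C^\infty(S^*Y)$, put
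\[
\mu_\pi(\phi)=\int_X\phi\;\iota_\pi(v)\,\overline{\iota_\pi(\delta_N)}\,dx,
\]
which is independent of $N$ once $N$ is large. If $k=0$ and $\phi$ is a function on $Y$, this is $\int_Y\phi|u_\pi|^2$. The classical variance is the Hermitian form
\[
V(\phi,\phi')=\int_{-\infty}^\infty\langle g_\tau\phi,\phi'\rangle\,d\tau,
\]
and we put $\phi^{\sym}=(\phi+w\phi)/2$. The functional $\mu_\pi$ vanishes on every eigenspace which is not even, so only even ones need be considered.

\begin{theorem}\label{main}
There is a constant $c_\OO>0$, depending only on $\OO$, with the following property. Let $k\in2\Z$, let $\sigma$ and $\sigma'$ be even, and let $\phi\in\sigma$ and $\phi'\in\sigma'$ be $K$-finite and $M$-invariant. Then
\[
\lim_{T\to\infty}\frac1T\sum_{\substack{\pi\in\Ff_k\\ r_\pi\le T}}L(1,\Ad\pi)\,\mu_\pi(\phi)\overline{\mu_\pi(\phi')}=
\begin{cases}c_\OO\,L(1/2,\sigma)\,V(\phi^{\sym},\phi'^{\,\sym})&\text{if }\sigma=\sigma',\\0&\text{if }\sigma\ne\sigma'.\end{cases}
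\]
\end{theorem}

In particular, if $\phi$ is an even $L^2$ normalised Hecke--Maass form of eigenvalue $1+r^2$, then
\begin{equation}\label{sph}
\sum_{\substack{\pi\in\Ff_0\\ r_\pi\le T}}L(1,\Ad\pi)\left|\int_Y\phi|u_\pi|^2\right|^2=\left(c_\OO\,L(1/2,\sigma)\,\frac{\pi\tanh(\pi r/2)}{r}+o(1)\right)T.
\end{equation}
The weights $L(1,\Ad\pi)$ are the same as in \cite{LS,Zh,N3}. We do not remove them, and the proof gives no rate of convergence.

\begin{cor}\label{cor}
Let $\sigma$ be even and spherical, with $L(1/2,\sigma)\neq0$. Then
\[
\sum_{\substack{\pi\in\Ff_0\\ r_\pi\le T}}\frac{L(1/2,\Ad\pi\times\sigma)}{L(1,\Ad\pi)}\sim c\,L(1,\Ad\sigma)\,T^3.
\]
\end{cor}

\section{Theta Lifts}\label{lifts}

\subsection{The Weil Representation}

Let $\Sym$ be the space of real symmetric $2\times2$ matrices. If $E$ is a Euclidean space and $y\in E^2$, let $\Gr(y)\in\Sym$ be its Gram matrix. For $t\in\R^2$ we write $t^2=\Gr(t)=(t_it_j)$.

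Let $\GG=Sp(4,\R)$, let $U=\{u_S:S\in\Sym\}$ be the Siegel unipotent subgroup, and let $P=GL(2,\R)U^-$ be the opposite parabolic. The Weil representation $\omega$ on Schwartz functions on $E^2$ satisfies
\[
\omega(u_S)\Phi(y)=e(\tr S\Gr(y))\Phi(y),\qquad\omega(l)\Phi(y)=|\det l|^{\dim E/2}\Phi(yl)\quad(l\in GL(2,\R)).
\]
The Lie algebra of $U^-$ acts by constant coefficient differential operators. We suppress the metaplectic cover, which only contributes locally constant factors of modulus one. Let $a_R$ be the scalar $R^{-1}\in GL(2,\R)$. Then $a_R^{-1}u_Sa_R=u_{R^2S}$, and for $p\in P$ the element $a_R^{-1}pa_R$ tends to the Levi part of $p$ as $R\to\infty$.

A $\Z$-basis of $\oo$ identifies $E\otimes\C$ with $E^2$. It gives an embedding $G\subset\GG$ with $\oo^2=\Z^4$, under which $\omega$ restricts to the Weil representation of $G$ for the character $e(\mathrm{Tr}(z/\sqrt{d_F}))$, where $d_F$ is the discriminant. In particular $\omega(m(z))\Phi(y)=|z|^{\dim E}\Phi(zy)$. Define
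\[
\Phi^\flat(x,y)=\int_E\Phi(x,x')e(-\langle x',y\rangle)\,dx'.
\]
A partial Fourier transform followed by a change of basis is an element $x_0\in\GG$, independent of $E$, for which
\begin{equation}\label{squeeze}
\Phi_R:=\omega(x_0a_R)\Phi\quad\text{satisfies}\quad\Phi_R(x+iy)=c\,\Phi^\flat(x/R,Ry)\qquad(x,y\in E).
\end{equation}

Let $H=SL(2,\R)\subset G$. Our character is trivial on $\R$, and one checks on generators that $x_0^{-1}Hx_0$ is the subgroup $SL(2,\R)$ of the Levi factor. The upper nilpotent element of $i\,\mathfrak{sl}(2,\R)$ acts on $\Phi^\flat$ by a multiple of $|x|^2-|y|^2$. Since $i\,\mathfrak{sl}(2,\R)$ is irreducible under $H$, it follows that for $Z\in i\,\mathfrak{sl}(2,\R)$,
\begin{equation}\label{Z}
\Ad(x_0a_R)^{-1}Z=R^2Z^++R^{-2}Z^-,\qquad Z^+\in\operatorname{Lie}U,\quad Z^-\in\operatorname{Lie}U^-,
\end{equation}
and that $Z\mapsto Z^+$ is bijective. There is therefore a smooth map $\varsigma$ from a neighbourhood of $0\in\Sym$ to $G$ with $\varsigma(0)=1$ and $\varsigma(S)x_0\in x_0u_SP$, and $(S,\eta)\mapsto\varsigma(S)\eta$, with $\eta\in H$, is a chart on $G$.

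Call a function $f$ on $\Q^2=F$ \emph{periodic} if, for some $N$, it is supported on $N^{-1}\Z^2$ and invariant under $N\Z^2$. Let $\langle f,f'\rangle$ be the mean of $f\overline{f'}$ per unit area, and put $f^-(t)=f(-t)$. For $s>0$ with $s^2\in\Q$, and a Schwartz function $b$ on $\R^2$, put
\[
\vartheta_{f,s}(b)=\sum_tf(t)b(st),\qquad\theta_R[f,b,s](g)=\vartheta_{f,s}(\omega(gx_0a_R)b)\quad(g\in G).
\]
We omit $s$ when it is $1$. For $\gamma\in Sp(4,\Z)$, the theta transformation law reads $\vartheta_{f,s}\circ\omega(\gamma)=\vartheta_{f^\gamma,s}$. Here $f\mapsto f^\gamma$ is unitary and commutes with $f\mapsto f^-$, and each $f$ has finitely many images up to scalars of modulus one. The elementary theta function $\theta_R$ is square integrable on
\[
X'=\Gamma'\backslash G,
\]
where $\Gamma'$ is a sufficiently small torsion free subgroup of finite index in $SL(2,\oo)$. As the even and odd Weil representations of $G$ are irreducible, $\|\theta_R\|_2\ll\|b\|_2$. We give $X'$ its probability measure.

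Let $\HH=\R K=\R\oplus\HH_0$ be Hamilton's quaternions, with $|y|^2=\det y$, so that $\HH\otimes\C=M_2(\C)$. For $\alpha\in\frac12\oo/\oo$, let $\OO_\alpha$ be the set of $y\in B$ of trace zero with $\alpha+y\in\OO$. Then
\begin{equation}\label{split}
\OO=\bigsqcup_\alpha\,(\alpha+\oo)\times\OO_\alpha.
\end{equation}
For a $K$-finite vector $\phi$ in an even $\sigma$, and a Schwartz function $\Phi$ on $\HH_0^2$, define
\[
h_R[\alpha,\Phi,\phi](g)=R^2\int_X\phi(x)\sum_{y\in\OO_\alpha}(\omega(g)\Phi_R)(x^{-1}yx)\,dx.
\]
We drop from the notation any data that are fixed. This is a theta lift from $PB^\times=SO(3)$. It is a cusp form on $X'$, it is orthogonal to all elementary theta functions, and its infinitesimal character depends only on $\sigma$ \cite{W}. Hence all the $h_R[\Phi]$ lie in one finite sum $\Pi$ of irreducible cuspidal subrepresentations of $L^2(X')$.

We say that $b\in C_c^\infty(\R^2)$ and $\Phi\in C_c^\infty(\HH_0^2)$ are \emph{transverse} if $t^2+\Gr(y)$ is positive definite for all $t\in\supp b$ and $y\in\supp\Phi$. The following is the main step in the proof of theorem \ref{main}.

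\begin{theorem}\label{indep}
Let $(b,\Phi)$ and $(b',\Phi')$ be transverse. Put $\theta_R=\theta_R[f,b]$ and $h_R=h_R[\alpha,\Phi,\phi]$, and define $\theta'_R$ and $h'_R$ with primed data. Then $\|\theta_Rh_R\|_2\ll1$ as $R\to\infty$, uniformly for $(b,\Phi)$ in bounded sets with fixed supports. Moreover,
\[
\lim_{R\to\infty}\int_{X'}(\theta_R\overline{\theta'_R}-\mm)\,h_R\overline{h'_R}\,dg=0,\qquad\text{where}\quad\mm=\langle f,f'\rangle\langle b,b'\rangle+\langle f,f'^-\rangle\langle b,b'^-\rangle.
\]
\end{theorem}

\subsection{Inner Products}

For $x\in\R^2$, define the $M$-invariant vector
\[
\phi[\Phi,x]=\int_K\Phi(x_1\kappa^{-1}\ee\kappa,\;x_2\kappa^{-1}\ee\kappa)\,\kappa\phi\,d\kappa.
\]
It satisfies $\phi[\Phi,-x]=w\,\phi[\Phi,x]$.

\begin{lemma}\label{rallis}
The norm $\|h_R[\Phi]\|_2$ is bounded by a Schwartz seminorm of $\Phi$, uniformly in $R$, and
\[
\lim_{R\to\infty}\sum_\alpha\langle h_R[\alpha,\Phi,\phi],h_R[\alpha,\Phi',\phi']\rangle=c\,\delta_{\sigma\sigma'}L(1/2,\sigma)\int_{\R^2}V(\phi[\Phi,x],\phi'[\Phi',x])\,dx.
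\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ consist of the infinite place and the primes dividing $2d_F$ or ramified in $B$. We use the Rallis inner product formula \cite{GQT}, as in \cite{N2}. For lifts formed with Schwartz--Bruhat functions $\Phi_{\mathcal S},\Phi'_{\mathcal S}$ at $\mathcal S$ and the standard ones elsewhere, it states that the inner product is
\[
c\,\delta_{\sigma\sigma'}L^{\mathcal S}(1/2,\sigma)\int_{PB^\times(F_{\mathcal S})}\langle\Ad(g)\Phi_{\mathcal S},\Phi'_{\mathcal S}\rangle\langle g\phi,\phi'\rangle\,dg.
\]
By (\ref{split}), summing over $\alpha$ replaces the first matrix coefficient at each finite $\mathfrak p\in\mathcal S$ by a constant times $\operatorname{vol}(\OO_{\mathfrak p}\cap g\OO_{\mathfrak p}g^{-1})$. If $B$ splits at $\mathfrak p$, this is proportional to $N\mathfrak p^{-j}$, where $j$ is the distance by which $g$ moves the base point of the tree. The Hecke recursion evaluates the local integral as $c(1-N\mathfrak p^{-2})L(1/2,\sigma_{\mathfrak p})$. If $B$ ramifies at $\mathfrak p$, the local integral and $L(1/2,\sigma_{\mathfrak p})$ are constants. Our sum is therefore
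\[
c\,\delta_{\sigma\sigma'}L(1/2,\sigma)\,R^4\int_G\langle\Ad(g)\Phi_R,\Phi'_R\rangle\langle g\phi,\phi'\rangle\,dg.
\]

Write $g=\kappa_1^{-1}g_\tau\kappa_2$, with $dg=c\sinh^2\tau\,d\kappa_1d\tau\,d\kappa_2$. The element $g_\tau$ fixes $\ee$. On the components perpendicular to $\ee$, in the variables of $\Phi^\flat$, it acts by
\[
(x,y)\mapsto(x^*,y^*)=(x\cosh\tau-R^{-2}Jy\sinh\tau,\;y\cosh\tau+R^2Jx\sinh\tau),
\]
where $J$ is a quarter turn. Use $y^*$ in place of $x$ as a variable of integration. The Jacobian is $(R^2\sinh\tau)^{-2}$, and $x,x^*\to0$ for fixed $y$, $y^*$ and $\tau>0$. Hence $R^4\sinh^2\tau\,\langle\Ad(g_\tau)\Phi_R,\Phi'_R\rangle$ is bounded by Schwartz seminorms and tends to
\[
c\int_{\R^2}\Phi(x_1\ee,x_2\ee)\overline{\Phi'(x_1\ee,x_2\ee)}\,dx.
\]
The matrix coefficients of $\sigma$ decay exponentially, so dominated convergence applies. The symmetry $x\mapsto-x$ extends the $\tau$ integral to $\R$.
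\end{proof}

Let $M_R^2=\sum_D|h_R[\omega(D)\Phi]|^2$, where $D$ runs over a basis of the elements of degree at most two in the enveloping algebra of $\GG$. By (\ref{Z}), the real Casimir operator of $G$ acts on $h_R[\Phi]$ through multiplication of $\Phi$ by $R^4$ times a nonzero $H$-invariant quadratic form in $\Gr(y)$, plus a bounded combination of the $\omega(D)$. That form is a multiple of the determinant. As $h_R$ is a Casimir eigenfunction, we have the pointwise bound
\begin{equation}\label{cone}
h_R[R^4\det\Gr(y)\cdot\Phi]\ll M_R.
\end{equation}

\subsection{Weak Limits}

For $x\in\GG$, let $\hgt(x)^{-1/2}$ be the length of the shortest nonzero vector of $\Z^4x$. On $X'$, the function $\hgt$ is comparable to the usual height in the cusps.

\begin{lemma}\label{weak}
Let $\Phi\in C_c^\infty(\HH_0^2\smallsetminus0)$.
\begin{enumerate}
\item For all $u\in\Pi$ and $Y_0\ge1$ we have $\int_{\hgt>Y_0}|u|^2\ll Y_0^{-2}\|u\|_2^2$.
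\item Every weak limit of $|h_R[\Phi]|^2dg$ is a multiple of $dg$.
\item For all $f,b,s$, the functions $h_R[\Phi]\,\overline{\theta_R[f,b,s]}$ tend weakly to $0$ as measures on $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we may take $\Pi$ irreducible. By uniqueness of Whittaker models, the $n$th Fourier coefficient of $u$ at a given cusp is $C(n)W_u(m(\sqrt n)g)$, where $\int|W_u(m(z))|^2d^\times z=\|u\|_2^2$. Parseval's formula for one bounded form, whose Kirillov function is $1$ on a large annulus, gives $\sum_{D\le|n|\le2D}|C(n)|^2\ll1$. The mass of $u$ above height $Y_0$ is then a constant times
\[
\int_K\int_{\C^\times}|W_{\kappa u}(m(z))|^2\,|z|^{-4}\sum_{|n|<|z|^2/Y_0}|nC(n)|^2\,d^\times z\,d\kappa\ll Y_0^{-2}\|u\|_2^2.
\]

For (2) we use semiclassical defect measures on $T^*X'=X'\times\mathfrak g^*$, with Planck constant $R^{-2}$; see \cite[Chapter 5]{Zw}. Let $\nu$ be a defect measure of $h_R$. No mass escapes in $X'$, by (1). None escapes in $\mathfrak g^*$, since derivatives of $h_R$ of order $j$ have norm $O(R^{2j})$. By (\ref{Z}) there is a $Z$ such that $h_R[\Phi]$ is a constant times $R^{-2}Zh_R[\Phi/|y|^2]$, up to $o(1)$ in $L^2$. Hence $\nu$ gives no mass to the zero section.

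The two Casimir operators have fixed eigenvalues on $h_R$. Therefore $\nu$ is supported where their symbols vanish, and is invariant under their Hamiltonian flows. Identifying $\mathfrak g^*$ with $\mathfrak g$, this says that $\nu=\int\nu_\xi\,d\bar\nu(\xi)$, where $\xi\neq0$ is nilpotent and $\nu_\xi$ is a probability measure on $X'$ invariant under $\exp(\C\xi)$.

For $\beta\in C_c^\infty(\mathfrak g)$, the operator $\int\beta(Z)\exp(Z/R^2)\,dZ$ preserves $\Pi$ and multiplies $\nu$ by $|\hat\beta(\xi)|^2$. Apply (1) to the right translates of the resulting forms. We find that, for almost every $\xi$,
\[
\nu_\xi\{g:\hgt(gg_1)>Y_0\}\ll Y_0^{-2}\quad\text{for all }g_1\in G\text{ and }Y_0\ge1.
\]
A suitable one parameter family of $g_1$ pushes every compact orbit of $\exp(\C\xi)$ into a cusp, so these orbits carry no mass. By Dani's theorem \cite{D}, an ergodic probability measure for a maximal unipotent subgroup of $G$ is either $dg$ or carried by a compact orbit. Hence $\nu_\xi=dg$.

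For (3), pass to a finite cover on which $\theta_R$ is defined, and take a mixed defect measure of $h_R$ and $\theta_R$. It is invariant under the same flows, and is absolutely continuous with respect to $\nu$ by Cauchy--Schwarz. As $\exp(\C\xi)$ is ergodic for $dg$, its density depends only on $\xi$. Its integral against each $\hat\beta(\xi)$ vanishes, because $\theta_R$ is orthogonal to $\Pi$. It is therefore zero.
\end{proof}

\section{A Counting Problem}\label{counting}

In this section we bound the operators that will control the off-diagonal terms. Fix $C\ge1$, on which implied constants may depend, and let $R$ be large. For $d>0$ and $|s|\le2$, define an operator on $L^2(\R)$ by
\[
P^d_su(x)=\sum_{\substack{m,n\in d\Z,\ |n|\le CR\\|s(2x-sn)-m|\le C/R}}u(x-sn).
\]
Its kernel is nonnegative and symmetric, so by Schur's test its norm is at most its largest row sum $\sup_xP_s^d1(x)$. For $L=d_1\Z\times d_2\Z$, let $P_s$ be the compression of $P_s^{d_1}\otimes P_s^{d_2}$ to the region $R/C\le|x|\le CR$, and put
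\[
\Delta(L)=\prod_i\max(d_i,d_i^{-1}).
\]
Let $P_s^\circ$ be obtained from $P_s$ by compressing further to $|x_1|\ge R/C$ and deleting the terms with $m_1=m_2=0$. Define the major arcs
\[
\mathfrak M(Q_0)=\{s:|s^2q-a|\le Q_0/R^2\text{ for some integers }1\le q\le Q_0,\ 1\le a\le5q\}.
\]

\begin{prop}\label{count}
There is an absolute constant $\delta>0$ such that the following hold.
\begin{enumerate}
\item For every $L$, $\ d_1d_2\big\|\int_{-2}^2P_s\,ds\big\|\ll\Delta(L)$.
\item If $L=d\Z\times\Z$ with $1\le d\le\sqrt R$, and $Q_0\ge1/2$, then
\[
d\,\Big\|\int_{[-2,2]\smallsetminus\mathfrak M(Q_0)}P^\circ_s\,ds\Big\|\ll d^{-\delta}+Q_0^{-\delta}.
\]
\end{enumerate}
\end{prop}

Consider the unimodular lattice $\{(n/R,R(s^2n+m)):m,n\in\Z\}$. Choose a shortest vector $(q/R,R(s^2q-a))$ in the sup norm, and call its length $1/\alpha(s)$. Then $1\le\alpha(s)\le R$, and we may assume that $q\ge1$ and $0\le a\le5q$. A row sum of $P_s^d$ counts the points of this lattice in a square of side $2C/d$. Hence
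\begin{equation}\label{row}
P_s^d1\ll1+\alpha(s)/d\quad(d\ge1),\qquad P_s^d1\ll\alpha(s)/d^2\quad(d\le1).
\end{equation}
Let $E_0$ be the set of $s$ with $a=0$. For $A$ a power of two, let $E_A$ be the set with $a\ge1$ and $A\le\alpha(s)<2A$. We shall see that $E_A$ has measure $O(A^{-2})$, so the next lemma improves slightly on the triangle inequality.

\begin{lemma}\label{ortho}
There is an absolute $\delta_1\in(0,1/2)$ such that, for any measurable family of operators $N_s$ of norm at most one,
\[
\Big\|\int_{E_A}N_s\otimes P^d_s\,ds\Big\|\ll(1+d^{-2})\,A^{-1}\min(A,R/A)^{-\delta_1}.
\]
\end{lemma}

\begin{proof}
Put $Q=R/A$ and $J=\min(A,Q)^{4\delta_1}$. If $s\in E_A$ then $q\le Q$ and $|s^2q-a|\le1/AR$. For given $(a,q)$, this confines $s$ to a set of measure $O(1/AR\sqrt{aq})$. Thus $E_A$ has measure $O(A^{-2})$, and the part with $a\le Q/J$ has measure $O(A^{-2}J^{-1/2})$. We discard that part using (\ref{row}). In the rest, $a$ and $q$ lie in $[Q/5J,5Q]$, and each pair accounts for measure $O(J/A^2Q^2)$. It is now enough to prove
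\begin{equation}\label{TT}
\iint\|P^d_sP^d_{s'}\|\,ds\,ds'\ll(1+d^{-2})^2A^{-2}J^{-1/2}.
\end{equation}

Let $C_1$ be a large constant. Call $(s,s')$ \emph{bad} if $2\ell\sqrt{aqa'q'}$ is within $C_1/A$ of an integer for some $1\le\ell\le J$. Fix $a,q,q',\ell$. For $j\ge1$, the function $a'\mapsto2j\ell\sqrt{aqa'q'}$ has third derivative of size $j/Q$, up to factors $J^{O(1)}$. Van der Corput's third derivative test \cite[Theorem 5.11]{T}, applied on dyadic ranges, gives
\[
\sum_{Q/J<a'\le5Q}e\big(2j\ell\sqrt{aqa'q'}\big)\ll J^{O(1)}j^{1/6}Q^{5/6}.
\]
By the Erd\H os--Tur\'an inequality, $O(Q/A+J^{O(1)}Q^{6/7})$ values of $a'$ are bad. The bad pairs therefore have measure $\ll A^{-4}J^{O(1)}(A^{-1}+Q^{-1/7})$. This is $O(A^{-4}/J)$ if $\delta_1$ is small, which is acceptable by (\ref{row}).

Suppose $(s,s')$ is not bad. Rescale $x$ by $d$, so that $m,n\in\Z$. Cut the ranges of $n$ and of $2sx-s^2n-m$ into intervals of lengths $R$ and $1/R$. This writes each of $P_s^d$ and $P^d_{s'}$ as a sum of $O(1+d^{-2})$ pieces, whose row sums are $O(A)$. We bound the row sum at $x$ of a product of two pieces.

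The $n$ occurring in the first piece lie in $O(1)$ progressions $n_0+\ell q$ with $|\ell|\ll A$. If the second piece has a nonzero row at $x'$, then multiplying its defining condition by $q'$ shows that $2q's'x'$ lies in a fixed interval of length $O(1/A)$ modulo one. Suppose this holds at $x'=x-sn$ for two values of $n$ that differ by $\ell q$. Then $2\ell qq'ss'$ is within $O(1/A)$ of an integer. For $1\le\ell\le J$ we have
\[
2\ell qq'|ss'|=2\ell\sqrt{aqa'q'}+O(J^{3/2}A^{-2}),
\]
so this is impossible when $C_1$ is large. Only $O(A/J)$ values of $n$ contribute, and the row sum is $O(A^2/J)$.

Thus $P^d_sP^d_{s'}$ has row sums $\ll(1+d^{-2})^2A^2/J$. Its column sums are $\ll(1+d^{-2})^2A^2$, and Schur's test gives (\ref{TT}).
\end{proof}

\begin{proof}[Proof of proposition \ref{count}]
We first treat $E_0$, on which $|s|\le R^{-1/2}$ and $\alpha(s)=\min(R,1/s^2R)$. Consider a row $x$. In case (1) we may assume by symmetry that $|x_1|\gg R$, and in case (2) this is given. The function $s\mapsto s(2x_1-sn_1)$ has derivative of size $R$. So each pair $(m_1,n_1)$ occurs for a set of $s$ of measure $O(R^{-2})$, on which $\alpha(s)\ll R/(1+m_1^2)$. Applying (\ref{row}) in the second variable, the row sum is
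\[
\ll(1+d_2^{-2})\Big(1+\frac R{d_1}\Big)\frac1R\sum_{m_1\in d_1\Z}\frac1{1+m_1^2}\ll(1+d_1^{-2})(1+d_2^{-2}).
\]
This suffices for (1). In case (2), $m_1=0$ forces $s\ll R^{-2}$ and hence $m_2=0$, so that term is absent and the row sum is $O(d^{-3})$.

By (\ref{row}) and lemma \ref{ortho}, the set $E_A$ contributes $O(\Delta(L)\min(A,R/A)^{-\delta_1})$ to (1). Summing over $A$ proves (1).

For (2), put $A_0=d^{1-\delta_1/2}$. The derivative of $s(2x_1-sn_1)$ is $2(x_1-sn_1)$, which is $\gg R$ in absolute value on the support of the kernel of $P^\circ_s$. Each of the $O(R^2/d^2)$ pairs $(m_1,n_1)$ therefore occurs for a set of $s$ of measure $O(R^{-2})$. By Schur's test, the sets $E_A$ with $A\le A_0$ contribute $O(d\cdot d^{-2}A_0)=O(d^{-\delta_1/2})$ in total.

If $R/A\le Q_0$ then $E_A\subset\mathfrak M(Q_0)$. By (\ref{row}) and lemma \ref{ortho}, the remaining $A$ contribute
\[
\ll\sum_{A_0<A<R/Q_0}\Big(1+\frac dA\Big)\min(A,R/A)^{-\delta_1}\ll dA_0^{-1-\delta_1}+A_0^{-\delta_1}+Q_0^{-\delta_1}.
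\]
This proves (2) with $\delta=\delta_1/4$.
\end{proof}

\section{Theta Sums and the Wave Equation}\label{waves}

Fix $C_0\ge1$. Let $\Tt\subset\R^2$ and $\Kk\subset\Sym$ be compact subsets of the balls of radius $C_0$, such that $t^2+\xi\ge C_0^{-1}I$ for $t\in\Tt$ and $\xi\in\Kk$. We consider functions on $\Sym$ of the form
\begin{equation}\label{model}
\theta(S)=\frac{\sqrt{d_1d_2}}R\sum_{t\in L}f(t)b(t/R)e(\tr St^2),\qquad\Psi(S)=\int_{R^2\Kk}\widehat\Psi(\xi)e(\tr S\xi)\,d\xi,
\end{equation}
where $|f|,|b|\le1$ and $\supp b\subset\Tt$. The norm
\[
\|\Psi\|_R^2=\int\big(1+R^{-4}(\det\xi)^2\big)|\widehat\Psi(\xi)|^2d\xi
\]
measures how nearly $\Psi$ solves the wave equation $\det(\partial_S)\Psi=0$. Let $\theta'$ and $\Psi'$ be a second such pair, with the same $L$ and with sets $\Tt',\Kk'$. If $f$ and $f'$ are periodic, define $\mm$ as in theorem \ref{indep}, taking $\langle f,f'\rangle$ to be the mean over $L$.

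By a \emph{rational theta sum} we mean a function $R^{-1}\sum_\ell f_1(\ell)b_1(\ell/R)e(\tr S\ell^2)$, where $b_1\in C_c^\infty(\R^2)$ and $f_1$ is a periodic function on a lattice commensurable with $sL$, for some $s$ with $s^2\in\Q$.

\begin{prop}\label{inverse}
Let $R$ be large.
\begin{enumerate}
\item We have $\|\theta\Psi\|_2\ll\Delta(L)^{1/2}\|\Psi\|_R$, with a constant depending only on $C_0$.
\item Suppose also that $\xi_{11}\ge C_0^{-1}$ on $\Kk\cup\Kk'$, and let $\epsilon>0$. There is a $d=d(\epsilon,C_0)$ for which the following holds with $L=d\Z\times\Z$. Fix periodic $f,f'$, and let $b,b'$ range over a bounded subset of $C_c^\infty$. Then there are a constant $C_2$ and finitely many rational theta sums $\theta_i$, with data independent of $R$, such that for all large $R$,
\[
\Big|\int(\theta\overline{\theta'}-\mm)\Psi\overline{\Psi'}\,dS\Big|\le\epsilon\|\Psi\|_R\|\Psi'\|_R+C_2\|\Psi'\|_2\sum_i\big\|\widehat{\Psi\overline{\theta_i}}\big\|_{L^2(|\zeta|\le C_2)}.
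\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Reduction to counting.} Suppose first that every $\xi\in\supp\widehat\Psi$ has the form $x^2+O(D)$, with $D$ fixed and $|\det(t,x)|\gg R^2$ for all $t\in R\Tt$. Suppose the same of $\Psi'$. We have
\begin{equation}\label{expand}
\int\theta\overline{\theta'}\Psi\overline{\Psi'}=\frac{d_1d_2}{R^2}\sum_{t,t'\in L}f(t)\overline{f'(t')}\,b(t/R)\overline{b'(t'/R)}\int\widehat\Psi(\xi)\overline{\widehat{\Psi'}(\xi+t^2-t'^2)}\,d\xi.
\end{equation}
If $(t,t',\xi)$ contributes, write $\xi=x^2+O(D)$ and $\xi+t^2-t'^2=x'^2+O(D)$. Then $t^2+x^2=t'^2+x'^2+O(D)$. The matrices with rows $(t,x)$ and $(t',x')$ therefore differ by an element of $O(2)$ on the left, up to $O(D/R)$. After changing the sign of $x'$, and replacing $t'$ by a suitable $t''=\pm t'$, this element is a rotation through an angle $\beta$ of at most a right angle. With $s=\tan(\beta/2)\in[-1,1]$, $m=t''-t$ and $n=t''+t$, we obtain
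\begin{equation}\label{rot}
x'=x-sn+O(D/R),\qquad m=s(2x-sn)+O(D/R).
\end{equation}

These relations persist when $x$ moves by $1/R$ and $s$ moves by $R^{-2}$, so they hold on a set of $(x,s)$ of measure $\gg R^{-4}$. For $|x|\asymp R$, let $u(x)$ be the $L^2$ norm of $\widehat\Psi$ on the ball of radius $O(D)$ about $x^2$, and define $u'$ similarly. Then $\|u\|_2\ll_DR^{-1}\|\Psi\|_2$. Insert the integral over $(x,s)$ in (\ref{expand}) and apply Cauchy--Schwarz in $\xi$. With $C=C(C_0,D)$ in the definition of $P_s$, the sum (\ref{expand}) with absolute values inside is
\begin{equation}\label{reduce}
\ll_Dd_1d_2R^2\int\langle P_su',u\rangle\,ds\ll_Dd_1d_2\Big\|\int P_s\,ds\Big\|\,\|\Psi\|_2\|\Psi'\|_2.
\end{equation}

\emph{Proof of (1).} We use the standard decomposition into translates of the cone. Write $\xi=x^2+\tau I$, where $\tau$ is the smaller eigenvalue of $\xi$. On $R^2\Kk$ the larger eigenvalue has size $R^2$, so $|\det\xi|\asymp R^2|\tau|$. If $\Psi_j$ is the part of $\Psi$ with $j\le\tau<j+1$, then $\sum(1+j^2)\|\Psi_j\|_2^2\ll\|\Psi\|_R^2$.

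Let $c_0>0$ be small. For $|j|\le c_0R^2$, the function $e(-j\tr S)\Psi_j$ satisfies our assumption with $D=1$. So (\ref{reduce}) and proposition \ref{count} give $\|\theta\Psi_j\|_2\ll\Delta(L)^{1/2}\|\Psi_j\|_2$, which we sum over $j$ by Cauchy--Schwarz. The rest of $\Psi$ has $L^2$ norm $O(R^{-2}\|\Psi\|_R)$, and for it we use the trivial bound
\begin{equation}\label{sup}
\|\theta\|_\infty\ll R\,\Delta(L)^{1/2}.
\end{equation}

\emph{Proof of (2).} We now have $|x_1|,|x'_1|\gg R$ in the argument above. The terms of (\ref{expand}) with $t'=\pm t$ give $(\mm+o(1))\langle\Psi,\Psi'\rangle$. The others have $m\ne0$, so they are controlled by $P_s^\circ$. Use proposition \ref{count} (2) with $Q_0=1/2$, for which there are no major arcs. It gives $\|\theta\Psi_j\|_2\ll\|\Psi_j\|_2$, uniformly in $d\le\sqrt R$.

Let $\chi_0\in C_c^\infty(\R)$ equal $1$ near $0$, and multiply $\widehat\Psi$ and $\widehat{\Psi'}$ by $\chi_0(\det\xi/DR^2)$. By the last bound, this changes the integral in (2) by $O(D^{-1/2}\|\Psi\|_R\|\Psi'\|_R)$, uniformly in $d$ once $R$ is large. We fix $D$ to make this small compared with $\epsilon$. We then fix $d$ and $Q_0$ to make $O_D(d^{-\delta}+Q_0^{-\delta})$ small compared with $\epsilon$.

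Let $\Sigma$ be the finite set of $s>0$ with $s^{\pm2}=a/q$, where $q\le Q_0$ and $a\le5q$. For $s\in\Sigma$ and $t,t'\in L$, put
\[
\ell_s=\tfrac12\big(s^{-1}(t'-t)+s(t'+t)\big),\qquad\ell'_s=\tfrac12\big(s^{-1}(t'-t)-s(t'+t)\big),
\]
so that $\ell_s^2+t^2-t'^2=\ell_s'^2$. If (\ref{rot}) holds with a parameter in $\mathfrak M(Q_0)$, then $x=\pm\ell_s+O(1/R)$ for some $s\in\Sigma$. Hence $|\xi-\ell_s^2|\le C_3$, where $C_3=C_3(C_0,D,Q_0)$. So the part of (\ref{expand}) in which $t'\neq\pm t$ and $\xi$ lies outside all these balls involves only the minor arcs. It is small by (\ref{reduce}) and proposition \ref{count} (2).

If one of the balls meets the support of the integrand, then $|\det(t,\ell_s)|\gg R^2$, and hence $|\det(t,t')|\gg R^2$. In that case $t'\ne\pm t$, and the balls for different $s\in\Sigma$ are disjoint. What remains of (\ref{expand}) is therefore the sum over $s\in\Sigma$ of
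\[
\frac d{R^2}\int_{|\zeta|\le C_3}\sum_{\ell,\ell'}f_s(\ell,\ell')\,b_{s,\zeta,R}(\ell/R,\ell'/R)\,\widehat\Psi(\ell^2+\zeta)\overline{\widehat{\Psi'}(\ell'^2+\zeta)}\,d\zeta.
\]
Here $f_s$ is periodic on a lattice commensurable with $sL\times sL$, so it is a finite sum of products $f_1(\ell)f_2(\ell')$. We have put the factors $\chi_0$ into $b_{s,\zeta,R}$, so that $\Psi$ and $\Psi'$ are again the original functions. Since $\det(\ell^2+\zeta)/R^2$ is a polynomial in $\ell/R$ with bounded coefficients, the $b_{s,\zeta,R}$ form a bounded subset of $C_c^\infty(\R^4)$.

Separate the variables in $b_{s,\zeta,R}$ by a Fourier series. This gives a rapidly convergent sum of products of expressions
\[
R^{-1}\sum_\ell f_1(\ell)b_1(\ell/R)\widehat\Psi(\ell^2+\zeta)=\widehat{\Psi\overline{\theta_1}}(\zeta),
\]
with $\theta_1$ a rational theta sum. The balls $|\xi-\ell^2|\le C_3$ have bounded overlap, so Cauchy--Schwarz gives
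\begin{equation}\label{bessel}
\big\|\widehat{\Psi\overline{\theta_1}}\big\|_{L^2(|\zeta|\le C_3)}\ll\|b_1\|_\infty\|\Psi\|_2.
\end{equation}
We apply (\ref{bessel}) to every factor involving $\Psi'$, and to all but finitely many of those involving $\Psi$. This proves (2).
\end{proof}

\section{Asymptotic Independence}\label{independence}

We now prove theorem \ref{indep}. Fix smooth nonnegative functions $\psi$ on $\Sym$ and $\chi$ on $H$, supported very near $0$ and $1$, with $\int\psi^2=\int\chi=1$. For $\rho\ge1$ and a function $u$ on $X'$, define
\[
A_\rho u(g)=\iint u(g\,\varsigma(S/\rho^2)\,\eta)\,\psi(S)^2\chi(\eta)\,dS\,d\eta.
\]
This is convolution with a smooth compactly supported probability density on $G$. Let $A_\rho^+$ be defined in the same way, with slightly wider cutoffs.

\subsection{Local Coordinates}

\begin{lemma}\label{local}
For $R$ large in terms of $\rho$, and all $g$,
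\[
A_\rho(|\theta_Rh_R|^2)(g)\ll\hgt(gx_0a_\rho)\,\big(A_\rho^+(M_R^2)(g)+R^{-1}\big).
\]
The implied constant is independent of $g$, $\rho$ and $R$.
\end{lemma}

\begin{proof}
By reduction theory we may write
\begin{equation}\label{siegel}
gx_0a_\rho=\gamma\,\dd\,\kappa,
\end{equation}
with $\gamma\in Sp(4,\Z)$, $\dd\in GL(2,\R)$ diagonal and positive, and $\kappa$ in a fixed compact set. The translates of $UP$ by Weyl elements cover $\GG$. These elements lie in $Sp(4,\Z)$ and normalise the diagonal group, so we may assume that the compact set lies in $UP$.

Put $R_1=R/\rho$. For small $S$ we have $\kappa u_S\in u_{S_1}P$, where $S\mapsto S_1$ is a diffeomorphism with uniform bounds. It follows that
\begin{equation}\label{chart}
g\,\varsigma(S/\rho^2)\,\eta\,x_0a_R=\gamma\,\dd\,u_{S_1}a_{R_1}\,p,\qquad p=l\,\exp\big(O(R_1^{-2})\big)\in lU^-.
\end{equation}
Here $l=l(S_1,\eta)\in GL(2,\R)$ is bounded, and these bounds also hold for all derivatives in $(S_1,\eta)$. If the supports of $\psi$ and $\chi$ are small enough, $l$ is nearly constant. By transversality, there are then sets $\Tt$ and $\Kk$ as in section \ref{waves}, with a uniform $C_0$, which contain fixed neighbourhoods of all the sets $(\supp b)l^{-1}$ and $\Gr((\supp\Phi)l^{-1})$.

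We first describe $\theta_R$ in these coordinates. Choose $N$ so that every $f^\gamma$ is supported on $N^{-1}\Z^2$, and put $L=N^{-1}\Z^2\dd$. Then $\Delta(L)\ll\hgt(gx_0a_\rho)$. By (\ref{chart}), $\theta_R$ is the sum (\ref{model}) at scale $R_1$, with coefficients $Nf^\gamma(t\dd^{-1})$ and amplitude $\omega(p)b$.

Expand the $U^-$ part of $p$ by Taylor's formula. The amplitude becomes a bounded smooth family of functions supported in $\Tt$, plus a Schwartz function of size $O(R_1^{-100})$. The latter is negligible by (\ref{sup}), which also holds for Schwartz amplitudes. We remove the dependence of the former on $S_1$ by a rapidly convergent Fourier series.

For fixed $\eta$, put
\[
\Psi(S_1)=\psi(S)\,|dS/dS_1|^{1/2}\,h_R(g\,\varsigma(S/\rho^2)\,\eta).
\]
Let $\Phi_1$ be a smooth family of functions supported in $\supp\Phi$, indexed by $S_1$. Differentiating (\ref{chart}) in a direction $Z\in\Sym$ gives
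\begin{equation}\label{deriv}
\partial_Zh_R[\Phi_1]=h_R\big[2\pi iR_1^2\tr(Z\Gr(yl^{-1}))\,\Phi_1+\omega(D_Z)\Phi_1+\partial_Z\Phi_1\big],
\end{equation}
where $D_Z\in\operatorname{Lie}\GG$ is bounded, along with its derivatives. Apply this twice. The term of order $R_1^4$ in $\det(\partial)\Psi$ is a bounded multiple of $h_R[R_1^4\det\Gr(y)\Phi]$, which is $O(M_R)$ by (\ref{cone}). The other terms are $O(R_1^2M_R)$. Hence
\begin{equation}\label{Xnorm}
\int\|\Psi\|_{R_1}^2\,\chi(\eta)\,d\eta\ll A_\rho^+(M_R^2)(g).
\end{equation}

Finally, $\widehat\Psi$ is essentially supported in $R_1^2\Kk$. For $\xi$ outside this set, $|R_1^2\Gr(yl^{-1})-\xi|\gg R_1^2+|\xi|$ on $\supp\Phi$. We may divide $\Phi_1$ by this quantity and integrate by parts using (\ref{deriv}), whose terms all preserve supports. After $j$ steps we get
\[
\widehat\Psi(\xi)\ll_j(R_1^2+|\xi|)^{-j}\sup_{\Phi_1}\|h_R[\Phi_1]\|_\infty,
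\]
with $\Phi_1$ in a bounded set. The sup norm on the cuspidal representation $\Pi$ is bounded by a Sobolev norm, so the supremum is $R^{O(1)}$, with exponent independent of $j$. By (\ref{sup}) we may discard this part of $\widehat\Psi$. The lemma now follows from (\ref{Xnorm}) and proposition \ref{inverse} (1).
\end{proof}

Take $\rho=1$, integrate over $g$, and use lemmas \ref{rallis} and \ref{weak} (1). This gives the bound $\|\theta_Rh_R\|_2\ll1$ of theorem \ref{indep}, with the stated uniformity, and also
\begin{equation}\label{tight}
\int_{\hgt>Y_0}|\theta_Rh_R|^2\,dg\ll Y_0^{-1}.
\end{equation}

\subsection{The Limiting Density}

Pass to a subsequence along which $(\theta_R\overline{\theta'_R}-\mm)h_R\overline{h'_R}\,dg$ converges weakly to a finite complex measure $\nu$. By (\ref{tight}) and lemma \ref{weak} (1), it suffices to show that $\nu(X')=0$.

By a partition of unity we may assume that $\Phi$ and $\Phi'$ have very small supports, which avoid $0$ by transversality. Right translation by $H$ moves $b,b',\Phi,\Phi'$ by a common element of $SL(2,\R)$, and changes neither the integral nor $\mm$. So we may also assume that $\Gr(y)_{11}>0$ on both supports.

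Let $\nu_\rho=A_\rho\nu$. This is a continuous function, and it is the pointwise limit of $A_\rho$ applied to our sequence. By lemma \ref{weak} (2), $\limsup_RA_\rho^+(M_R^2)(g)\ll1$ uniformly in $g$ and $\rho$. So lemma \ref{local} gives
\[
|\nu_\rho(g)|\ll\hgt(gx_0a_\rho).
\]
Siegel's mean value formula says that the average over $g\in X'$ of the number of nonzero points of $\oo^2g$ in a set is proportional to its volume. Since $x_0a_\rho$ preserves volume, the set where $\hgt(gx_0a_\rho)>Y_0$ has measure $O(Y_0^{-2})$, uniformly in $\rho$. The functions $\nu_\rho$ are therefore uniformly integrable.

As $\rho\to\infty$, they converge weakly to the average $\nu_\infty$ of the right translates of $\nu$ by $H$ against $\chi$. Hence $\nu_\infty\in L^1(X')$. Each $\nu_\rho$ is an average of right translates of $\nu_\infty$ by the elements $\varsigma(S/\rho^2)$, which tend to $1$. It follows that
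\begin{equation}\label{L1}
\nu_\rho\to\nu_\infty\ \text{ in }L^1(X'),\qquad\int\nu_\infty\,dg=\nu(X').
\end{equation}

\begin{lemma}\label{good}
For every $\epsilon>0$ there is a nonempty open set $\mathcal U\subset Sp(4,\Z)\backslash\GG$ such that $\nu_\rho(g)\ll\epsilon$ whenever $\rho$ is large and $gx_0a_\rho\in\mathcal U$.
\end{lemma}

\begin{proof}
Take $d$ from proposition \ref{inverse} (2). Choose $N$ as above for both $f$ and $f'$, and put $\dd=\operatorname{diag}(Nd,N)$, so that $L=d\Z\times\Z$. Let $\mathcal U$ be the image of $\dd\mathcal N$, where $\mathcal N$ is a small neighbourhood of $1$ in $\GG$. Fix $g$ and $\rho$ such that (\ref{siegel}) holds with $\kappa\in\mathcal N$, and let $R\to\infty$.

As $\mathcal N$ shrinks and $\rho$ grows, the function $l$ in (\ref{chart}) tends to $x_0^{-1}\eta x_0$ in $C^\infty$. By proposition \ref{inverse} (1) and (\ref{Xnorm}), we may therefore replace the amplitudes $\omega(p)b$ and $\omega(p)b'$ by their values at $p=x_0^{-1}\eta x_0$, with an error of at most $\epsilon$. These do not depend on $S_1$. By unitarity, the constant $\mm$ for the resulting sums is that of theorem \ref{indep}.

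Apply proposition \ref{inverse} (2) for each $\eta$, and integrate against $\chi$. By (\ref{Xnorm}) the first term contributes $O(\epsilon)$. It remains to show that, for each rational theta sum $\theta_i$, the function $\widehat{\Psi\overline{\theta_i}}(\zeta)$ of $(\zeta,\eta)$ tends to $0$ locally in $L^2$.

Read (\ref{chart}) backwards. It shows that $\theta_i(S_1)$ is the value at $g\varsigma(S/\rho^2)\eta$ of a function $\theta_R[f_i,\omega(p)^{-1}b_i,s_i]$, with $f_i$, $b_i$ and $s_i$ fixed. The amplitudes $\omega(p)^{-1}b_i$ converge as $R\to\infty$, as smooth families of Schwartz functions. Expand them in Fourier series in $(S,\eta)$, and use $\|\theta_R[b]\|_2\ll\|b\|_2$. Lemma \ref{weak} (3) then shows that $\Psi\overline{\theta_i}$ tends weakly to $0$ in $(S_1,\eta)$. Hence $\widehat{\Psi\overline{\theta_i}}$ tends weakly to $0$ in $(\zeta,\eta)$.

Differentiating in $\zeta$ multiplies $\Psi$ by a bounded function. Since $x_0^{-1}Hx_0$ commutes with $a_R$, differentiating in $\eta$ replaces $\Psi$ by a function that is $O(M_R)$. By (\ref{bessel}), which holds for any $\Psi\in L^2$, the functions $\widehat{\Psi\overline{\theta_i}}$ and their first derivatives are locally bounded in $L^2$. Rellich's theorem now gives strong convergence.
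\end{proof}

To finish, we use the equidistribution of expanding horospheres \cite{KM}: for any $x\in\GG$, the translates by $a_\rho$ of an absolutely continuous probability measure on $xU$ equidistribute in $Sp(4,\Z)\backslash\GG$ as $\rho\to\infty$. For $g_0\in G$ we have $g_0\varsigma(S)\eta x_0a_\rho=g_0x_0u_Sa_\rho\,p_\rho(S,\eta)$, where $p_\rho$ converges uniformly to a continuous function. Cutting into small cells, we deduce that
\[
\int_{X'}\beta(gx_0a_\rho)\,u(g)\,dg\to\int\beta\cdot\int_{X'}u\,dg
\]
for all $u\in L^1(X')$ and $\beta\in C_c(Sp(4,\Z)\backslash\GG)$.

Take $\beta\ge0$ supported in $\mathcal U$, with integral $1$. By (\ref{L1}) and lemma \ref{good},
\[
\|\nu_\infty\|_1=\lim_{\rho\to\infty}\int\beta(gx_0a_\rho)|\nu_\infty|\,dg=\lim_{\rho\to\infty}\int\beta(gx_0a_\rho)|\nu_\rho|\,dg\ll\epsilon.
\]
As $\epsilon$ is arbitrary, $\nu(X')=0$. This completes the proof of theorem \ref{indep}.

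\section{Computation of the Variance}\label{variance}

We now deduce theorem \ref{main} by computing an inner product of theta functions in two ways, following the plan of \cite{N2,N3}.

If $y\in\HH^2$ is a linearly independent pair, the Gram--Schmidt process gives an orthonormal pair. This may be written $(\kappa_1^{-1}\kappa_2,\;\kappa_1^{-1}\ee\kappa_2)$, with $\kappa_1,\kappa_2\in K$ unique up to left multiplication by a common element of $M$. Let $\Xi$ be a smooth compactly supported function on the positive definite matrices. Let $v_1,v_2\in W_j$, with $j$ even, have $K$-types of dimension at most $N$. Then
\[
\Phi(y)=\Xi(\Gr y)\,v_1(\kappa_1)\overline{v_2(\kappa_2)}
\]
is a well defined even function in $C_c^\infty(\HH^2)$. We put
\[
\Theta_\phi(g)=\int_X\phi(x)\sum_{\gamma\in\OO}(\omega(g)\Phi_R)(x^{-1}\gamma x)\,dx.
\]

\subsection{The Main Term}

Write $\HH^2=\R^2\times\HH_0^2$, so that $\Gr(t,y)=t^2+\Gr(y)$. By a partition of unity and Fourier series, $\Phi$ is a rapidly convergent sum $\sum b_i\otimes\Phi_i$ of transverse pairs, with finitely many distinct supports. By (\ref{split}),
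\[
R^2\Theta_\phi=\sum_i\sum_\alpha\theta_R[1_{\alpha+\oo},b_i]\;h_R[\alpha,\Phi_i,\phi].
\]
The functions $1_{\alpha+\oo}$ are even and orthonormal. Theorem \ref{indep} and lemma \ref{rallis} therefore give
\begin{equation}\label{upper}
\|\Theta_\phi\|_2\ll R^{-2}
\end{equation}
and, with $\Phi_t=\Phi(t,\cdot)$,
\[
R^4\langle\Theta_\phi,\Theta_{\phi'}\rangle\to c\,\delta_{\sigma\sigma'}L(1/2,\sigma)\iint V\big(\phi[\Phi_t,x],\;\phi'[\Phi_t+\Phi_{-t},x]\big)\,dt\,dx.
\]

Now take $j=k$ and $(v_1,v_2)=(v,\delta_N)$, with $N$ large. Consider the pair with entries $t_i+x_i\kappa^{-1}\ee\kappa$. If $\det(t,x)>0$, we may take $\kappa_1=\kappa$ and $\kappa_2=m\kappa$, where $m\in M$ is the unit vector along $t_1+x_1\ee$. Since $\phi$ is $M$-invariant, $\int v(\kappa)\overline{\delta_N(\kappa)}\,\kappa\phi\,d\kappa=\phi$. Hence $\phi[\Phi_t,x]$ is $\Xi(t^2+x^2)\phi$ times a scalar of modulus one, and the same scalar occurs for $\phi'$. If $\det(t,x)<0$ we get $w\phi$ in place of $\phi$. As $\Phi$ is even, $\phi'[\Phi_{-t},x]=w\,\phi'[\Phi_t,x]$. The form $V$ is invariant under $w$, so
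\begin{equation}\label{geom}
R^4\langle\Theta_\phi,\Theta_{\phi'}\rangle\to c\,\delta_{\sigma\sigma'}L(1/2,\sigma)\,V(\phi^{\sym},\phi'^{\,\sym})\iint|\Xi(t^2+x^2)|^2\,dt\,dx.
\end{equation}

\subsection{The Spectral Expansion}

We return to general $v_1,v_2$. The term $\gamma=0$ does not contribute to $\Theta_\phi$, because $\phi$ has mean zero. The terms of norm $n\ne0$ form the kernel of $|n|T_n$ composed with convolution by $y\mapsto(\omega(g)\Phi_R)(\sqrt n\,y)$. Let $\phi_\pi$ be the compression to $\pi$ of multiplication by $\phi$. Expanding the kernel spectrally gives $\Theta_\phi=\sum_\pi\Theta_{\phi,\pi}$, where
\begin{align*}
\Theta_{\phi,\pi}(g)&=\sum_{n\ne0}|n|^{-1}\lambda_\pi(n)\,W_{\phi,\pi}(m(\sqrt n)g),\\
W_{\phi,\pi}(g)&=\tr\Big(\phi_\pi\int_G(\omega(g)\Phi_R)(y)\,\pi(y)\,dy\Big).
\end{align*}
By Shimizu's theorem \cite{Sh}, $\Theta_{\phi,\pi}$ is the restriction to $G$ of a cusp form in the Jacquet--Langlands transfer of $\pi$, and $W_{\phi,\pi}$ is its Whittaker function. The series $\sum\lambda_\pi(n)\overline{\lambda_{\pi'}(n)}|n|^{-2s}$ has residue $c\,\delta_{\pi\pi'}L(1,\Ad\pi)$ at $s=1$. The Rankin--Selberg method therefore gives
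\begin{equation}\label{spec}
\langle\Theta_\phi,\Theta_{\phi'}\rangle=c\sum_\pi L(1,\Ad\pi)\int_{\C^\times}W_{\phi,\pi}(m(z))\overline{W_{\phi',\pi}(m(z))}\,d^\times z.
\end{equation}
Only $K$-types of dimension at most $N$ occur in the trace. We write $\|\phi_\pi\|_N$ for the Hilbert--Schmidt norm of the compression of $\phi_\pi$ to these.

\subsection{Archimedean Integrals}

For $\pi\in\Ff_{j'}$, let $r'_\pi$ be the constant multiple of $r_\pi/R^2$ defined by $\exp(2ir_\pi x/R^2)=e(r'_\pi x)$. For $\varrho>0$ and $b\in\R$, let $\Xi(\varrho,b,r')$ be the value of $\Xi$ at the Gram matrix of the vectors $(\varrho,0)$ and $(b,r'/\varrho)$, whose determinant is $r'^2$. Put
\[
\Ww(r')=\int_0^\infty\!\!\int_\R|\Xi(\varrho,b,r')|^2\,db\,d\varrho.
\]
By polar coordinates,
\begin{equation}\label{mass}
\int_0^\infty\Ww(r')\,dr'=c\iint|\Xi(t^2+x^2)|^2\,dt\,dx.
\end{equation}

\begin{lemma}\label{arch}
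Let $\pi\in\Ff_{j'}$. Put $\Lambda_\pi(\phi)=\langle\phi\,\iota_\pi v_1,\iota_\pi v_2\rangle$ if $j'=j$, and $\Lambda_\pi(\phi)=0$ otherwise. As $R\to\infty$, uniformly in $\pi$, the integral in (\ref{spec}) is
\[
R^{-6}\Big(c\,\Ww(r'_\pi)\Lambda_\pi(\phi)\overline{\Lambda_\pi(\phi')}+o(1)\,(1+r'_\pi)^{-10}\|\phi_\pi\|_N\|\phi'_\pi\|_N\Big).
\]
Each of the finitely many other $\pi$ that occur contributes $O(R^{-6})$.
\end{lemma}

\begin{proof}
We must evaluate the operator $|z|^4\int_G\Phi_R(zy)\pi(y)\,dy$. Write $y=\kappa(\sqrt{1+|u|^2}+iu)$ with $\kappa\in K$ and $u\in\HH_0$, so that $dy=c\sqrt{1+|u|^2}\,d\kappa\,du$. If $\beta$ is the argument of $z$, the real and imaginary parts of $zy$ have squared lengths $|z|^2(\cos^2\beta+|u|^2)$ and $|z|^2(\sin^2\beta+|u|^2)$.

The function $\Phi^\flat(x,y)$ is Schwartz and is supported where $|x|\asymp1$. By (\ref{squeeze}), the integrand therefore decays rapidly away from the region where $|z|\asymp R$ and $u,\sin\beta\ll R^{-2}$. The decay of the matrix coefficients of $\pi$ supplies a positive power of $|z|$ as $z\to0$. As the operator is even in $z$, we may assume that $\beta$ is near $0$.

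Put $|z|=R\varrho$, and replace $\beta$ and $u$ by $\beta/R^2$ and $u/R^2$. Then $\Phi_R(zy)$ tends to $c\,\Phi^\flat(\varrho\kappa,\varrho\kappa(\beta+u))$. The Iwasawa $A$-component of $\kappa_2\exp(iu)$ is $g_\tau$, with $\tau=2\langle u,\kappa_2^{-1}\ee\kappa_2\rangle+O(|u|^2)$. So on a fixed $K$-finite vector, and for bounded $r'_\pi$, the operator $\pi(\kappa^{-1}y)$ is asymptotic to multiplication by
\[
\kappa_2\mapsto e\big(r'_\pi\langle u,\kappa_2^{-1}\ee\kappa_2\rangle\big).
\]
The infinitesimal form of this fact is used in \cite{SV,Ma}.

The $u$ integral now inverts three of the four Fourier transforms in $\Phi^\flat$. With $\kappa=\kappa_1^{-1}\kappa_2$, we find that $R^2$ times our operator is asymptotic to the one with kernel
\begin{multline*}
c\,\varrho\int_\R\Phi\Big(\varrho\kappa,\;\kappa\big(b+\tfrac{r'_\pi}\varrho\kappa_2^{-1}\ee\kappa_2\big)\Big)e(-\varrho\beta b)\,db\\
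=c\,v_1(\kappa_1)\overline{v_2(\kappa_2)}\;\varrho\int_\R\Xi(\varrho,b,r'_\pi)e(-\varrho\beta b)\,db.
\end{multline*}
By dominated convergence this holds in $L^2(d\beta\,d\varrho/\varrho)$. On $W_{j'}$, the trace of $\phi_\pi$ against the kernel $v_1\otimes\overline{v_2}$ is $\Lambda_\pi(\phi)$. Since $d^\times z=cR^{-2}d\beta\,d\varrho/\varrho$, Plancherel's formula in $\beta$ proves the lemma for bounded $r'_\pi$.

For large $r'_\pi$ we integrate by parts with the Casimir operator. Its eigenvalue has size $r_\pi^2$, and each application to $\Phi_R(zy)$ costs $R^4$, so we gain any power of $r'_\pi$. Estimating trivially after the same change of variables proves the last assertion.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Multiplying $\Xi$ by a function of the determinant, we can arrange for $\Ww$ to be the square of any real function in $C_c^\infty(0,\infty)$.

First take $\Ww\ge1$ on $[1,2]$. Sum (\ref{upper}) and (\ref{spec}) over $|j|\le N$, and over $v_1,v_2$ in orthonormal bases of the $K$-types of dimension at most $N$. The sum of the $|\Lambda_\pi(\phi)|^2$ is $\|\phi_\pi\|_N^2$, so for $r'_\pi\in[1,2]$ the main term in lemma \ref{arch} dominates the error. Dropping the other $\pi$ by positivity and summing dyadically, we obtain
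\begin{equation}\label{apriori}
\sum_{r_\pi\le T}L(1,\Ad\pi)\|\phi_\pi\|_N^2\ll T\qquad(T\ge1).
\end{equation}
It follows that the errors in lemma \ref{arch} contribute $o(R^{-4})$ to (\ref{spec}).

Now take $(v_1,v_2)=(v,\delta_N)$, so that $\Lambda_\pi=\mu_\pi$ on $\Ff_k$. Comparing (\ref{geom}) with (\ref{spec}), and using (\ref{mass}), gives
\[
R^{-2}\sum_{\pi\in\Ff_k}L(1,\Ad\pi)\,\mu_\pi(\phi)\overline{\mu_\pi(\phi')}\,\Ww(r'_\pi)\to c\,\delta_{\sigma\sigma'}L(1/2,\sigma)V(\phi^{\sym},\phi'^{\,\sym})\int_0^\infty\Ww(r')\,dr'.
\]
Finally, let $\Ww$ approximate the characteristic function of $(0,1]$. The error near $0$ is controlled by (\ref{apriori}). The error near $1$ is controlled by Cauchy--Schwarz and the case $\phi=\phi'$ of the last formula.
\end{proof}

\section{Interpretation in Terms of $L$ Functions}\label{moment}

We finish by proving (\ref{sph}) and corollary \ref{cor}. Let $\phi\in\sigma$ be a spherical unit vector of eigenvalue $1+r^2$. Then $\langle g_\tau\phi,\phi\rangle$ is the spherical function $\varphi_r(\tau)=\sin(r\tau)/(r\sinh\tau)$. Hence $V(\phi,\phi)=\pi\tanh(\pi r/2)/r>0$, which gives (\ref{sph}).

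Apply Ichino's formula \cite{I} to $u_\pi$, $\overline{u_\pi}$ and $\phi$. The data are unramified at the finite primes where $B$ splits. At the other finite primes the three representations are characters with trivial product, and the local factors are constants. The formula therefore reads
\[
|\mu_\pi(\phi)|^2=c\,\frac{L(1/2,\sigma)L(1/2,\Ad\pi\times\sigma)}{L(1,\Ad\pi)^2L(1,\Ad\sigma)}\int_0^\infty\varphi_{r_\pi}(\tau)^2\varphi_r(\tau)\sinh^2\tau\,d\tau.
\]
The integral equals $r_\pi^{-2}\int_0^\infty\sin^2(r_\pi\tau)\varphi_r(\tau)\,d\tau$. By the Riemann--Lebesgue lemma it is asymptotic to $V(\phi,\phi)/4r_\pi^2$, in agreement with the order of magnitude found in \cite{Ma}. Substitute this in (\ref{sph}) and cancel $L(1/2,\sigma)V(\phi,\phi)$. The terms all have the same sign, so partial summation gives corollary \ref{cor}.

\end{document}
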